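# The $\sigma_k$ curvature equation with measure data and its application to the singular $\sigma_k$ Yamabe problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a closed four-manifold with positive Yamabe constant and positive total $\sigma_2$ curvature. We prove that every nonnegative measure of the correct total mass is the $\sigma_2$ curvature of a weakly admissible conformal metric, which is unique up to scaling. This correspondence is a homeomorphism, and its inverse has an explicit modulus of continuity. The same holds for $\sigma_k$ on the sphere $S^{2k}$. The main new ingredients are a heat flow which preserves admissibility on a curved background and a scale invariant estimate for the curvature along this flow.

As an application we treat the $\sigma_k$ Yamabe problem with an arbitrary measure as its singular part. We find the sharp threshold for existence, and we extend the Gursky–Streets uniqueness theorem to all weak solutions.

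## 1. Introduction

Let $(M^n,g)$ be a closed connected Riemannian manifold with Schouten tensor $A$. The Schouten tensor of $g_u=e^{-2u}g$ is
$$A_u=A+\nabla^2u+\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2g .$$
Let $\Gamma_k^+$ be the Gårding cone, and let $\mathcal C_k^+$ be the set of smooth $u$ with $A_u\in\Gamma_k^+$. Throughout the paper we assume:

**(H)** $n=2k\ge4$, $A\in\Gamma^+_k$, and either $n=4$ or $g$ is locally conformally flat.

By Chang–Gursky–Yang [CGY1], a four-dimensional conformal class contains such a metric exactly when its Yamabe constant and its total $\sigma_2$ curvature are positive. For $k\geq3$, (H) leaves the spherical space forms [GVW]. Under (H) the *curvature measure*
$$\sigma_k[u]=\sigma_k(g_u^{-1}A_u)\,dV_u=\sigma_k(A_u)\,dV$$
has a total mass $\kappa$ which does not depend on $u$ [V]. We write $\kappa_*$ for its value on the round sphere. When $n=4$, $\kappa_*=4\pi^2$.

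Gursky and Streets [GS] used this measure to define a Riemannian structure on $\mathcal C_2^+$, and proved that the $\sigma_2$ Yamabe metric of [CGY2] is unique, except on the round sphere. Their geodesic equation was solved by He [He] for $k=2$ and by He–Xu–Zhang [HXZ] for $2k\le n$.

This theory is modelled on Kähler geometry, with $\sigma_k[u]$ in the role of the Monge–Ampère measure. In the Kähler setting the smooth theory has a singular counterpart. The Calabi–Yau theorem holds for measures which do not charge pluripolar sets [GZ, Di], although uniqueness fails for general measures. Singular Kähler–Einstein metrics are unique up to automorphisms [Bn, BBEGZ]. On surfaces the equation for the curvature measure is linear, and the Alexandrov–Reshetnyak theory allows all measures. It is natural to ask which measures can be prescribed in the fully nonlinear conformal setting, and whether they determine the metric.

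Let $\Gamma$ be the closure of $\Gamma_k^+$ and $\Gamma^*$ its dual cone. For $u\in W^{1,2}(M)$, $A_u$ is a distribution. We call $u$ *weakly admissible*, and write $u\in\mathcal P$, if $A_u$ is nonnegative on every smooth $\Gamma^*$-valued tensor field. Let $\mathcal P_0=\{u\in\mathcal P:\int u\,dV=0\}$. Both sets carry the $L^1$ topology, and measures carry the weak topology. Our main result is the following.

**Theorem 1.** *Assume* (H). *The set $\mathcal C_k^+$ is dense in $\mathcal P$, and $u\mapsto\sigma_k[u]$ extends continuously to $\mathcal P$. The extension is a homeomorphism from $\mathcal P_0$ onto the space of all nonnegative Borel measures of mass $\kappa$. Moreover, if $u,v\in\mathcal P_0$ and the $1$-Wasserstein distance between $\sigma_k[u]$ and $\sigma_k[v]$ is at most $d\in(0,\frac12]$, then*
$$\|u-v\|_{L^n}\le C(M,g)\,|\log d|^{-1/n^3}.\tag{1.1}$$

Next let $\beta$ be any nonnegative Borel measure with $\beta(M)<\kappa$, and consider the singular $\sigma_k$ Yamabe problem
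$$\sigma_k[u]=\beta+e^{-nu}dV,\qquad u\in\mathcal P.\tag{1.2}$$
The case $\beta=0$ is the usual problem, and atoms of $\beta$ play the role of cone points. Put
$$\tau=\kappa-\beta(M),\qquad a=\max_{x\in M}\beta(\{x\}).$$

**Theorem 2.** *Assume* (H).

1. *If $\tau+2a<\kappa_*$, then (1.2) has a solution.*
2. *If $\tau+2a>\kappa_*$, then (1.2) has no solution.*
3. *If $u,v$ are solutions, then $g_v=\Phi^*g_u$ for a conformal diffeomorphism $\Phi$ preserving $\beta$. Moreover $u=v$, unless $(M,g)$ is conformal to the round sphere and $\beta$ is supported on at most two points.*

On the sphere, the condition in (1) says that each atom has less than half of the mass of $\beta$. This is the form of the condition of Troyanov [Tr] and Luo–Tian [LT] on $S^2$. We do not decide existence when $\tau+2a=\kappa_*$.

We normalize $\mathrm{Vol}(g)=1$ and omit $dV$ from integrals. The constants $c,C>0$ depend only on $(M,g)$, except in Section 4, where they may also depend on the data fixed in each proof.

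The closest earlier results known to us are the following. Trudinger–Wang [TW] developed Hessian measures, and Fang–Phuc [FP] recently proved uniqueness for the $k$-Hessian equation with measure data on Euclidean domains. For the $n$-Laplacian see [DHM]. Both of these operators are homogeneous in $u$, while $\sigma_k(A_u)$ is not. In conformal geometry, Ma–Wu [MW] studied the weak continuity of a $\sigma_k$ Yamabe measure. Fang–Wei [FW] computed the Gauss–Bonnet defect of a cone point and studied constant $\sigma_2$ curvature on conic four-spheres. Li–Nguyen [LN] proved existence and uniqueness of Green's functions for $k<n/2$. They showed that for $k=n/2$ such functions, with asymptotically flat ends, exist only on the sphere. Theorem 1 with atomic measures supplies a replacement in this case.

The proof of Theorem 1 has two key points. First, a damped heat flow preserves $\mathcal P$, because the gradient terms in $A_u$ produce a gain which absorbs the background curvature. Second, when $n=2k$ the change of $\sigma_k[u]$ along this flow satisfies a scale invariant estimate. It forces the difference of two solutions to lie in $W^{1,n}$, and a second use of the same estimate shows that the difference is constant.

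For Theorem 2 we borrow from pluripotential theory the ideas of Lelong numbers and Skoda's integrability theorem [De], and the free energy of Berman [Bm]. Parts (2) and (3) rest on the geodesic convexity discovered in [GS] and on the existence theorem of [HXZ].

## 2. Regularization

Let $P_t=e^{t\Delta}$ and $\ell(t)=1+\log(1/\sqrt t)$. The time $t$ always lies in $(0,1]$. In this section we prove the following.

**Theorem 2.1.** *There is $\Lambda=\Lambda(M,g)>0$ such that for every $u\in\mathcal P_0$ the smooth function*
$$u_t:=e^{-\Lambda t}P_tu$$
*belongs to $\mathcal P_0$. Moreover*
$$|\nabla P_tu|^2+|\nabla^2P_tu|\le C/t,\qquad |P_tu|\le C\ell(t),\qquad u\le P_tu+C,\qquad u\le C.\tag{2.1}$$

In particular $|u_t-P_tu|\le Ct\ell(t)$. A subscript $t$ will never denote a derivative.

Put $N(p)=\frac12|p|^2g-p\otimes p$, so that $A_u=A+\nabla^2u-N(\nabla u)$. Since $n=2k$, we have $N(p)\in\Gamma$. Let $T_{k-1}$ be the Newton transformation. We use the following standard facts [Ga]. The function $\sigma_k^{1/k}$ is concave on $\Gamma$, the elements of $\Gamma^*$ are positive semidefinite, and for $B,B'\in\Gamma$,
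$$|B|\le\operatorname{tr}B,\qquad T_{k-1}(B)\in\Gamma^*,\qquad T_{k-1}(B+B')\ge T_{k-1}(B).$$
By [GVW], $A_u\in\Gamma$ implies $Ric(g_u)\ge0$, with strict inequality if $A_u\in\Gamma_k^+$. A direct computation gives
$$A_{\theta u+(1-\theta)v}=\theta A_u+(1-\theta)A_v+\theta(1-\theta)N(\nabla u-\nabla v).\tag{2.2}$$
Hence $\mathcal P$ is convex. Taking the trace of $A_u$, we see that every $u\in\mathcal P$ satisfies
$$\Delta u+C_0\ge|\nabla u|^2,\qquad C_0=\max\operatorname{tr}A.\tag{2.3}$$
So $\mathcal P_0$ is bounded in $W^{1,2}$. For a $\Gamma^*$-valued $\Theta$ the quadratic form $\int\langle\Theta,N(\nabla u)\rangle$ is nonnegative, hence weakly lower semicontinuous. It follows that $\mathcal P_0$ is compact.

The heat kernel is bounded by $Ct^{-k}e^{-c\,d(x,y)^2/t}$, and we have the standard estimates
$$|\nabla P_tf|\le P_t|\nabla f|,\qquad\|\Delta P_tf\|_n\le Ct^{-1/2}\|\nabla f\|_n,\qquad\|\nabla^2P_tf\|_\infty\le Ct^{-1/2}\|\nabla f\|_\infty.\tag{2.4}$$
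The first one shows that if $u$ satisfies (2.3), then so does $u_t$, for any $\Lambda\geq0$.

The linearization of $A_u$ is
$$L_u\varphi=\nabla^2\varphi+\nabla u\otimes\nabla\varphi+\nabla\varphi\otimes\nabla u-\langle\nabla u,\nabla\varphi\rangle g.$$
For a symmetric tensor $H$ put $Q(H)=|H|^2g-2H^2=2\sum_iN(He_i)\in\Gamma$. If $u$ is smooth and satisfies (2.3), commuting derivatives gives
$$\Delta A_u=L_u(\Delta u)-Q(\nabla^2u)+O(1+|\nabla^2u|).\tag{2.5}$$
The term $Q$ is familiar from local $C^2$ estimates; see [Ch]. When $n=2k$ it can lie on $\partial\Gamma$. The next lemma shows that it is nevertheless coercive where we need it.

**Lemma 2.2.** *There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Suppose that $\Theta\in\Gamma^*$, $\operatorname{tr}\Theta=1$, and*
$$\operatorname{dist}(H-N(p),\Gamma)\le\varepsilon_0|H|,\qquad\langle\Theta,H-N(p)\rangle\le\varepsilon_0|H|.$$
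*Then $\langle\Theta,Q(H)\rangle\ge\varepsilon_0|H|^2$.*

*Proof.* By scaling we may take $|H|=1$. Taking the trace in the first hypothesis bounds $p$. If the lemma fails, compactness gives $\Theta,H,p$ with $|H|=1$ and
$$B:=H-N(p)\in\Gamma,\qquad\langle\Theta,B\rangle=0,\qquad\sum_ih_i^2(1-2\Theta_{ii})=0,$$
in a basis where $H=\operatorname{diag}(h_i)$. Since $N(e_i)\in\Gamma$, we have $\Theta_{ii}\le\frac12$.

If two eigenvalues $h_1,h_2$ are nonzero, then $\Theta_{11}=\Theta_{22}=\frac12$, so $\Theta$ annihilates $\operatorname{diag}(0,0,1,\dots,1)$. This is impossible, because that matrix is interior to $\Gamma$. Since $H=B+N(p)\in\Gamma$, we conclude that $H=e\otimes e$ for a unit vector $e$ with $\Theta(e,e)=\frac12$. Now
$$0\le\operatorname{tr}B-B(e,e)\le-\tfrac{n-3}2|p|^2.$$
Thus $p=0$ and $\langle\Theta,B\rangle=\frac12$, a contradiction. ∎

**Lemma 2.3.** *There is $\Lambda=\Lambda(M,g)$ such that the following holds. Let $u$ be smooth and satisfy (2.3). Let $y,z\ge0$ be smooth functions with $A_u+zg\in\Gamma$ and $\sigma_k^{1/k}(A_u+zg)\ge y$. Then*
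$$B:=A_{u_t}+e^{\Lambda t}(P_tz)g\in\Gamma,\qquad\sigma_k^{1/k}(B)\ge e^{-2\Lambda t}P_ty.$$

*Proof.* We argue as in Hamilton's tensor maximum principle [Ha]. Write $Z=e^{\Lambda t}P_tz$, $Y=e^{-2\Lambda t}P_ty$ and $H=\nabla^2u_t$. Consider the closed convex cone
$$\mathcal S=\{(B',y')\in\Gamma\times\mathbb R:\sigma_k^{1/k}(B')\ge y'\}.$$
It suffices to prove the lemma with $z$ replaced by $z+\delta$, $\delta>0$. So we may assume that $(B,Y)$ starts in the interior of $\mathcal S$.

Suppose that it reaches $\partial\mathcal S$ for the first time at some point. A supporting functional there has the form $\langle\Theta,B'\rangle-\alpha y'$, where $\Theta\in\Gamma^*$, $\operatorname{tr}\Theta=1$ and $\alpha\ge0$. Extend $\Theta$ by radial parallel transport. Then $f=\langle\Theta,B\rangle-\alpha Y$ satisfies $f=0$ and $(\partial_t-\Delta)f\le0$ at that point.

We have $\partial_tu_t=\Delta u_t-\Lambda u_t$ and $L_uu=A_u-A-N(\nabla u)$. So (2.5) gives
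$$(\partial_t-\Delta)A_{u_t}=Q(H)+\Lambda\big(A+N(\nabla u_t)-A_{u_t}\big)+O(1+|H|),$$
with an implied constant independent of $\Lambda$. At our point $\langle\Theta,A_{u_t}\rangle=\alpha Y-Z$ and $\langle\Theta,A\rangle\ge c$. Hence, with $b=1+Z+\alpha Y$,
$$0\ge(\partial_t-\Delta)f\ge\langle\Theta,Q(H)\rangle+c\Lambda b-C(1+|H|).$$
The tensor $H-N(\nabla u_t)=A_{u_t}-A$ lies within distance $Cb$ of $\Gamma$, and its pairing with $\Theta$ is at most $Cb$. If $|H|\ge Kb$ for a large $K=K(M,g)$, Lemma 2.2 makes the right side positive. If $|H|\le Kb$, the right side is positive once $\Lambda$ is large. This contradiction proves the lemma. ∎

*Proof of Theorem 2.1.* Since $|B|\le\operatorname{tr}B$ on $\Gamma$, both $A_u$ and $\nabla^2u$ are finite measures. Let $\mathbf P_t$ be the heat semigroup of the rough Laplacian on symmetric tensors. It is an $L^1$ contraction and preserves $\Gamma^*$-valued fields. By duality, $\mathbf P_\varepsilon A_u\in\Gamma$. We have
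$$(\partial_t-\Delta)\nabla^2P_tu=Rm*\nabla^2P_tu+\nabla Rm*\nabla P_tu.$$
Duhamel's formula and Gronwall's inequality bound $\|\nabla^2P_\varepsilon u-\mathbf P_\varepsilon\nabla^2u\|_1$ by $C\varepsilon$ times the total mass of $|\nabla^2u|+|\nabla u|$. This holds first for smooth functions, and then for $u$ by mollification in charts. Also, $N(\nabla u_\varepsilon)$ and $\mathbf P_\varepsilon N(\nabla u)$ both tend to $N(\nabla u)$ in $L^1$.

Thus $A_{u_\varepsilon}-\mathbf P_\varepsilon A_u\to0$ in $L^1$, and there are smooth $z_\varepsilon\ge0$ with $A_{u_\varepsilon}+z_\varepsilon g\in\Gamma$ and $\|z_\varepsilon\|_1\to0$. Apply Lemma 2.3 to $u_\varepsilon$ with $y=0$, and let $\varepsilon\to0$. This gives $A_{u_t}\in\Gamma$.

Testing (2.3) with the square of a cutoff function gives $\int_{B_r}|\nabla u|^2\le Cr^{n-2}$, and then the same bound for the measure $\Delta u+C_0$. The heat kernel bound yields
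$$|\nabla P_tu|^2\le\Delta P_tu+C_0\le C/t.$$
The Hessian bound follows from $|A_{u_t}|\le\operatorname{tr}A_{u_t}$. The rest of (2.1) follows by integrating $-C_0\le\partial_tP_tu\le C/t$, since $|P_1u|\le C$. ∎

By (2.2), $(1-t)u_t\in\mathcal C_k^+$. Hence $\mathcal C_k^+$ is dense in $\mathcal P$.

## 3. Existence and uniqueness

Write $T_u=T_{k-1}(A_u)$. Under (H) the Newton tensor of $g_u$ is divergence free for $g_u$ [V]. Since $n=2k$, this says that the linearization of $\sigma_k(A_u)$ is
$$\mathcal L_u\varphi:=\langle T_u,L_u\varphi\rangle=\operatorname{div}(T_u\nabla\varphi).\tag{3.1}$$
In particular $\mathcal L_u$ is symmetric. So there is a functional $\mathcal E$ on $\mathcal C_k^+$ with $d\mathcal E_u(\varphi)=\int\varphi\,d\sigma_k[u]$.

### 3.1. $L^n$ estimates

**Lemma 3.1.** *If $u,v\in\mathcal P$ are smooth and $w=u-v$, then*
$$c\int|\nabla w|^n\le\int w\,d(\sigma_k[v]-\sigma_k[u]).\tag{3.2}$$
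*If $u,v$ are smooth on a ball, $A_u,A_v\in\Gamma$ there, and $O=\{u>v\}$ is relatively compact in the ball, then $\sigma_k[u](O)\le\sigma_k[v](O)$.*

*Proof.* For a smooth nondecreasing function $\chi$, (3.1) gives
$$\int\chi(w)\,d(\sigma_k[v]-\sigma_k[u])=\int_0^1\!\!\int\chi'(w)\,T_{v+\theta w}(\nabla w,\nabla w)\,d\theta.$$
By (2.2), $T_{v+\theta w}\ge(\theta(1-\theta))^{k-1}T_{k-1}(N(\nabla w))$. Moreover $T_{k-1}(N(p))(p,p)=c|p|^n$. The choice $\chi(w)=w$ gives (3.2). For the second statement, let $\chi$ increase to the indicator function of $(0,\infty)$. ∎

**Proposition 3.2.** *For $u\in\mathcal P_0$ we have*
$$\|\Delta P_tu\|_n+\|\partial_tu_t\|_n\le Ct^{-1/2},\qquad\|u-P_tu\|_n+\|u-u_t\|_n\le Ct^{1/2}.\tag{3.3}$$
*Moreover $\mathcal P_0$ is compact in $L^q$ for every $q<\infty$.*

*Proof.* Let $t\le\frac13$. By (2.1), $|u_t-u_{3t}|\le C$. Both curvature measures have mass $\kappa$, so (3.2) gives $\|\nabla(u_t-u_{3t})\|_n\le C$. By (2.1) the same bound holds for $P_tu-P_{3t}u$. Then (2.4) gives
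$$\|\Delta(P_{2t}u-P_{4t}u)\|_n=\|\Delta P_t(P_tu-P_{3t}u)\|_n\le Ct^{-1/2}.$$
Summing over $t,2t,4t,\dots$ proves the first estimate, and integrating in $t$ proves the second.

Interpolation with (2.1) gives $\|\Delta P_tu\|_q\le Ct^{k/q-1}$ for $q\ge n$, which is integrable in $t$. So $\mathcal P_0$ is bounded in every $L^q$. Being compact in $L^1$, it is compact in every $L^q$. ∎

### 3.2. The curvature measure

Put
$$\eta_t(\varphi)=t\|\nabla^2\varphi\|_\infty+\sqrt t\,\|\nabla\varphi\|_\infty.$$
The following is our main estimate.

**Proposition 3.3.** *Let $u\in\mathcal P_0$, and let $\varphi=f_1-f_2$ with $f_1,f_2\in\mathcal P$ smooth. Then for $0<t'\le t$,*
$$\Big|\int\varphi\,d(\sigma_k[u_t]-\sigma_k[u_{t'}])\Big|\le C\,\eta_t(\varphi)^{1/n}.\tag{3.4}$$

*Proof.* For smooth $v,f\in\mathcal P$ we have $L_v(f-v)=A_f-A_v+N(\nabla f-\nabla v)$. Hence
$$\mathcal L_v(f-v)+k\sigma_k(A_v)=\langle T_v,A_f+N(\nabla f-\nabla v)\rangle\ge0.$$
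By (3.1) this function has integral $k\kappa$. Taking $f=f_1$ and $f=f_2$ and subtracting, we get
$$\|\mathcal L_v\varphi\|_1\le2k\kappa.$$
On the other hand, for $s\le t$, (2.1) gives
$$\|\mathcal L_{u_s}\varphi\|_\infty\le Cs^{1-k}\big(\|\nabla^2\varphi\|_\infty+s^{-1/2}\|\nabla\varphi\|_\infty\big)\le Cs^{-k}(s/t)^{1/2}\eta_t(\varphi).$$
We now use the symmetry of $\mathcal L_{u_s}$, Hölder's inequality, (3.3) and $k/n=\frac12$:
$$\begin{aligned}
\Big|\frac d{ds}\int\varphi\,d\sigma_k[u_s]\Big|=\Big|\int\partial_su_s\,\mathcal L_{u_s}\varphi\Big|
&\le\|\partial_su_s\|_n\,\|\mathcal L_{u_s}\varphi\|_1^{1-\frac1n}\,\|\mathcal L_{u_s}\varphi\|_\infty^{\frac1n}\\
&\le\frac Cs\Big(\frac st\Big)^{\frac1{2n}}\eta_t(\varphi)^{\frac1n}.
\end{aligned}$$
Integration over $s\in(t',t)$ completes the proof. ∎

Every smooth $\varphi$ with $\|\varphi\|_{C^2}\le c$ lies in $\mathcal P$. So for an arbitrary smooth $\varphi$, the left side of (3.4) is at most $Ct^{1/(2n)}\|\varphi\|_{C^2}$. Therefore the weak limit
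$$\sigma_k[u]:=\lim_{t\to0}\sigma_k[u_t]$$
exists, uniformly for $u\in\mathcal P_0$. It is a nonnegative measure of mass $\kappa$, and it is the classical one when $u$ is smooth. It depends continuously on $u$, because $u\mapsto u_t$ is continuous from $L^1$ to $C^2$. Estimate (3.4) remains true with $\sigma_k[u]$ in place of $\sigma_k[u_{t'}]$.

We set $\sigma_k[u+\mathrm{const}]=\sigma_k[u]$. As the unique continuous extension from $\mathcal C_k^+$, this measure depends only on the metric $g_u$ and is natural under conformal diffeomorphisms.

### 3.3. The stability estimate

**Proposition 3.4.** *Let $u,v\in\mathcal P_0$, $w=u-v$, $w_t=u_t-v_t$ and $\omega(t)=\sqrt t\,\|\nabla P_tw\|_\infty$. Then $\eta_t(w_t)\le C\omega(t/2)\le C$, and for $t\le\frac12$,*
$$c\int_{2t}^1\omega(s)^n\frac{ds}s\le\int|\nabla w_t|^n\le C\omega(t/2)^{1/n}+C\Big|\int w_t\,d(\sigma_k[u]-\sigma_k[v])\Big|.\tag{3.5}$$

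*Proof.* The bounds on $\eta_t(w_t)$ follow from (2.4) and (2.1). For the right inequality in (3.5), apply (3.2) to $u_t$ and $v_t$. Then apply (3.4) with $\varphi=w_t$ to each of $u$ and $v$.

For the left inequality put $h=|\nabla P_tw|$. Let $h^{**}(\lambda)$ be the largest average of $h$ over a set of volume $\lambda$. For $s\ge2t$, the kernel of $P_{s-t}$ has mass one and is bounded by $Cs^{-k}$. Hence
$$\omega(s)\le\sqrt s\,\|P_{s-t}h\|_\infty\le\sqrt s\,h^{**}(cs^k).$$
Substituting $\lambda=cs^k$ and using Hardy's inequality, we obtain
$$\int_{2t}^1\omega^n\frac{ds}s\le C\int_0^1h^{**}(\lambda)^n\,d\lambda\le C\int h^n\le C\int|\nabla w_t|^n.\qquad∎$$

### 3.4. Proof of Theorem 1

We first prove (1.1). We may assume that $d$ is small. By (2.1), the last term of (3.5) is at most $Cd\,t^{-1/2}$, which is at most $C\sqrt d$ for $t\ge d$. Taking $t=d$ gives $\int_{2d}^1\omega^n\,ds/s\le C$. So there is $s\in[2d,\sqrt d]$ with $\omega(s)^n\le C/|\log d|$.

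Now use (3.5) again, with $t=2s$. It gives $\|\nabla w_t\|_n^n\le C|\log d|^{-1/n^2}$. By (3.3) and the Poincaré inequality,
$$\|w\|_n\le C\sqrt t+C\|\nabla w_t\|_n\le C|\log d|^{-1/n^3}.$$
This proves (1.1). Letting $d\to0$ shows that $\sigma_k[\cdot]$ is injective on $\mathcal P_0$.

Next let $f>0$ be smooth with $\int f=\kappa$. The solvability of $\sigma_k(A_u)=f$ in $\mathcal C_k^+$ is standard, and Lemma 2.2 gives a short proof. Use the continuity method along the segment from $\sigma_k(A)$ to $f$. Openness holds because (3.1) is invertible on functions of mean zero.

For closedness, let $\Theta$ be the derivative of $\sigma_k^{1/k}$ at $A_u$ divided by its trace. This trace is at least $\sigma_k^{1/k}(g)$, so $\langle\Theta,A_u\rangle\le C(f)$. By concavity, $\langle\Theta,\Delta A_u\rangle\ge-C(f)$. At a maximum point of $\Delta u$, (2.5) therefore gives
$$\langle\Theta,Q(\nabla^2u)\rangle\le C(f)(1+|\nabla^2u|).$$
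Lemma 2.2 bounds $|\nabla^2u|$ at that point. Thus $\Delta u$ is bounded above on $M$. By (2.3) and $|A_u|\le\operatorname{tr}A_u$, this bounds $u$ in $C^2$. The Evans–Krylov and Schauder theorems give the higher estimates.

Smooth positive densities are dense among the measures of mass $\kappa$, and $\mathcal P_0$ is compact. So the continuous map $\sigma_k[\cdot]$ is onto. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism. ∎

## 4. The singular $\sigma_k$ Yamabe problem

When $e^{-nu}$ is integrable, put
$$G(u)=-\frac1n\log\int e^{-nu},\qquad\rho_u=e^{-n(u-G(u))}.$$
Up to adding a constant to $u$, equation (1.2) is equivalent to
$$\sigma_k[u]=\beta+\tau\rho_u\,dV,\qquad u\in\mathcal P_0.\tag{4.1}$$

### 4.1. Lelong numbers

**Lemma 4.1.** *There is $C_1=C_1(M,g)$ such that for $u\in\mathcal P_0$, $x\in M$ and $0<t\le s\le1$,*
$$-\frac{P_tu(x)}{\ell(t)}\le\gamma_s(u,x):=\frac{C_1-P_su(x)}{\ell(s)}.$$

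*Proof.* By density we may take $u$ smooth. Call the left side $b$. Since $u\le C$, we may assume $b>0$, and $b\le C$ by (2.1). Let $r=d(x,\cdot)$. By (2.1), $u\le b\log\sqrt t+C$ on $\{r\le\sqrt t\}$.

For $\psi=b\log r-Kr^2$ we compute
$$Ric(g_\psi)(\partial_r,\partial_r)=(n-1)(\psi_{rr}+\psi_r/r)+O(1+r|\psi_r|).$$
This is negative for $0<r\le r_0$, if $K$ is large and $r_0$ is small. Since $Ric(g_u)\ge0$, the function $u-\psi$ has no local maximum in $\{\sqrt t<r<r_0\}$. Hence $u\le b\log\max(r,\sqrt t)+C$ on $M$. Jensen's inequality and $P_s(r^2)(x)\le Cs$ now give $P_su(x)\le-b\ell(s)+C$. ∎

It follows that the *Lelong number*
$$\gamma(u,x):=\lim_{t\to0}\frac{-P_tu(x)}{\ell(t)}=\inf_s\gamma_s(u,x)\ge0$$
exists. It is affine in $u$ and upper semicontinuous on $\mathcal P_0\times M$. If $\gamma<b$ on a compact subset of $\mathcal P_0\times M$, then finitely many of the open sets $\{\gamma_s<b\}$ cover this subset. So on it
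$$P_tu(x)\ge-b\ell(t)-C\quad\text{for all }t.\tag{4.2}$$

**Lemma 4.2.** (a) *If $u\in\mathcal P_0$ and $e^{-nu}\in L^1$, then $\gamma(u,\cdot)<1$.*

(b) *If $\mathcal K\subset\mathcal P_0$ is compact and $\gamma<1$ on $\mathcal K\times M$, then $\sup_{\mathcal K}\int e^{-qu}<\infty$ for some $q>n$. In particular $G$ is continuous on $\mathcal K$, and $u\mapsto\rho_u$ is continuous from $\mathcal K$ to some $L^p$ with $p>1$.*

*Proof.* (a) We have $e^{-nP_su(x)}\le P_s(e^{-nu})(x)=o(s^{-k})$. So $\ell(s)+P_su(x)\to\infty$ as $s\to0$, and $\gamma_s(u,x)<1$ for small $s$.

(b) By semicontinuity, (4.2) holds on $\mathcal K\times M$ with some $b\in(0,1)$. Thus
$$\{u<-b\ell(t)-C-1\}\subset\{|u-P_tu|>1\}.$$
By (3.3) the last set has volume at most $Ce^{-n\ell(t)}$. So any $q\in(n,n/b)$ will do. ∎

To compare Lelong numbers with atoms, define
$$m(b)=|S^{n-1}|\binom{n-1}{k-1}\int_0^b\Big(\frac{y(2-y)}2\Big)^{k-1}dy,\qquad0\le b\le2.$$
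Let $\psi$ be a function of $r=d(x,\cdot)$, and let primes denote derivatives in $\log r$. Near $x$,
$$A_\psi=r^{-2}\big[\psi''\,dr\otimes dr+\psi'(2-\psi')N(dr)\big]+A+O(|\psi'|).\tag{4.3}$$
The value of $\sigma_k$ on the bracket is $(m(\psi'))'/|S^{n-1}|$. Applying this on $\mathbb R^n$ to the round metric gives $m(2)=\kappa_*$. Hence
$$m(2-b)=\kappa_*-m(b).\tag{4.4}$$

We use two families of radial functions. Let $\varrho_R=(R^2+r^2)^{1/2}$.

First, fix a cutoff function $\zeta$, supported in a small ball about $x$ and equal to one near $x$. By (4.3) there is $\varepsilon_1>0$ such that $f_R=\varepsilon_1\zeta\log\varrho_R$ lies in $\mathcal P$ for all $R\le1$.

Second, for $0<b<2$ let $\psi_{b,R}=b\log\varrho_R+\varrho_R$. Then $\psi',\psi''\ge r^2/\varrho_R$ and $\psi'\le b+r$. Since $dr\otimes dr+N(dr)=g/2$, the first term of (4.3) lies in $c\varrho_R^{-1}g+\Gamma$ for small $r$. So for small $\varepsilon=\varepsilon(b)$ and $r,R\le\varepsilon$,
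$$A_{\psi_{b,R}}\in\Gamma,\qquad\sigma_k[\psi_{b,R}](B(x,r))=m(\psi_{b,R}'(r))+O(r^2).\tag{4.5}$$

**Lemma 4.3.** *Let $u\in\mathcal P_0$ and $0<b<2$.*

(a) *If $\gamma(u,x)>b$, then $\sigma_k[u](\{x\})\ge m(b)$.*

(b) *If $\delta>0$ and $\sigma_k[u](B(x,\sqrt t))\ge m(b)+\delta$, then $P_tu(x)\le-b\ell(t)+C(M,g,b,\delta)$.*

*Proof.* In both parts let $\psi=\psi_{b,\sqrt t}$.

(a) Take finitely many distinct points $x_i$. For small $s$, the heat kernel bound and (3.3) give
$$\sum_i|s\Delta P_{2s}u(x_i)|^n\le s^n\sum_iP_s(|\Delta P_su|^n)(x_i)\le Cs^{n-k}\|\Delta P_su\|_n^n\le C,$$
with $C$ independent of the points. Averaging with respect to $ds/s$ yields $\sum_i\gamma(u,x_i)^n\le C$. So $\{\gamma(u,\cdot)>0\}$ is countable, and there are arbitrarily small $\varepsilon$ with $\gamma(u,\cdot)=0$ on $\partial B(x,\varepsilon)$.

Choose $\delta>0$ with $b+2\delta<\gamma(u,x)$, and set
$$O=B(x,\varepsilon)\cap\{\psi-2\delta\ell(t)>u_t\}.$$
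Fix $K>1$ and let $t$ be small. By (4.2), $O$ is relatively compact in $B(x,\varepsilon)$. By (2.1), it contains $B(x,K\sqrt t)$. Lemma 3.1 and (4.5) give
$$\sigma_k[u_t](B(x,\varepsilon))\ge\sigma_k[\psi](O)\ge m\Big(\frac{bK^2}{1+K^2}\Big)-o(1).$$
Let $t\to0$, then $K\to\infty$, then $\varepsilon\to0$.

(b) We may assume that $t$ is small in terms of $b$ and $\delta$. Let $R=K\sqrt t$ and $\varphi=(f_{2R}-f_R)/(\varepsilon_1\log2)$. Then $0\le\varphi\le1$ and $\eta_t(\varphi)\le C/K$. Also $\varphi\ge1-CK^{-2}$ on $B(x,\sqrt t)$, and $\varphi\le CK^{-2}$ outside $B(x,KR)$. By Proposition 3.3 we can fix $K=K(\delta)$ so that
$$\sigma_k[u_t](B(x,KR))>m(b)+\delta/2.$$
By (4.5) we can fix $\varepsilon$ so that $\sigma_k[\psi](B(x,\varepsilon))\le m(b)+\delta/2$.

Since $u_t\le C$, there is $C_2=C_2(b,\varepsilon)$ such that $O=B(x,\varepsilon)\cap\{u_t>\psi+C_2\}$ is relatively compact in $B(x,\varepsilon)$. By Lemma 3.1, $O$ cannot contain $B(x,KR)$. So $u_t\le\psi+C_2\le-b\ell(t)+C$ at some point of $B(x,KR)$. The gradient bound in (2.1) completes the proof. ∎

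Set $m^{-1}(y)=2$ for $y\ge\kappa_*$, and define
$$\bar\gamma=\int_0^1m^{-1}(a+\theta\tau)\,d\theta.$$
Pairing $\theta$ with $1-\theta$ and using (4.4), we see that
$$\tau+2a<\kappa_*\ \Rightarrow\ \bar\gamma<1,\qquad\qquad\tau+2a>\kappa_*\ \Rightarrow\ \bar\gamma>1.\tag{4.6}$$

### 4.2. Existence

For a probability measure $\nu$, Theorem 1 gives a unique $U(\nu)\in\mathcal P_0$ with $\sigma_k[U(\nu)]=\beta+\tau\nu$. Let
$$\bar U(\nu)=\int_0^1U\big((1-\theta)dV+\theta\nu\big)\,d\theta\in\mathcal P_0.$$
Both depend continuously on $(\beta,\tau,\nu)$, in every $L^q$ with $q<\infty$. For a bounded probability density $f$, identified with $f\,dV$, put
$$E(f)=\int f\,\bar U(f),\qquad\mathcal M(f)=\frac1n\int f\log f+E(f).$$

Suppose that $\beta$ is smooth and that $f$ is smooth and positive. With $U=U(f)$, the variation of $\int U\,d\sigma_k[U]-\mathcal E(U)$ is $\tau\int U\,\delta f$. Therefore
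$$\tau E(f)=\int U\,d\sigma_k[U]-\mathcal E(U)+\mathrm{const},\tag{4.7}$$
$$E(h)-E(f)=\int_0^1\!\!\int(h-f)\,U\big((1-\theta)f+\theta h\big)\,d\theta.\tag{4.8}$$
By approximation, (4.8) holds for all $\beta$ and all bounded probability densities $f,h$.

*Proof of Theorem 2(1).* By Lemma 4.3(a), dominated convergence and (4.6), we have $\gamma(\bar U(\nu),x)\le\bar\gamma<1$ for all $\nu$ and $x$. The functions $\bar U(\nu)$ form a compact set. So Lemma 4.2 gives $q>n$ with $\int e^{-q\bar U(\nu)}\le C$ for all $\nu$. By Jensen's inequality $-qE(f)\le\int f\log f+C$, and hence
$$\mathcal M(f)\ge\Big(\frac1n-\frac1q\Big)\int f\log f-C.\tag{4.9}$$

For $j\ge2$, let $f_j$ minimize $\mathcal M$ among the probability densities bounded by $j$. It exists because this set is weakly compact in $L^2$, $E$ is weakly continuous on it, and the entropy is lower semicontinuous. Let $U_j=U(f_j)$. By (4.8) and the convexity of the entropy, $f_j$ also minimizes $h\mapsto\frac1n\int h\log h+\int hU_j$ on the same set. Thus
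$$f_j=\min(j,\lambda_je^{-nU_j})$$
for a constant $\lambda_j>0$. Since $U_j\le C$ and $\int f_j=1$, the $\lambda_j$ are bounded.

We have $\mathcal M(f_j)\le\mathcal M(1)=0$, so (4.9) bounds the entropies of the $f_j$. Hence a subsequence converges weakly in $L^1$ to a probability density $f$, and $U_j\to u=U(f)$. All atoms of $\sigma_k[U_j]$ and $\sigma_k[u]$ have mass at most $a<\kappa_*/2=m(1)$. By Lemmas 4.3(a) and 4.2(b), $e^{-nU_j}\to e^{-nu}$ in $L^1$. Therefore $f=\rho_u$, and $u$ solves (4.1). ∎

### 4.3. Nonexistence

The regularization of a solution solves a nearby smooth problem of the same type.

**Lemma 4.4.** *If $u$ solves (4.1), then $\rho_{u_t}\to\rho_u$ in some $L^p$ with $p>1$. There are positive numbers $\tau_t\to\tau$ such that $\sigma_k(A_{u_t})\ge\tau_t\rho_{u_t}$. In particular $u_t\in\mathcal C_k^+$.*

*Proof.* The first statement follows from Lemma 4.2. Let $V_j\in\mathcal P_0$ be the smooth solution of $\sigma_k[V_j]=P_{1/j}\sigma_k[u]$. Then $V_j\to u$ by Theorem 1. Apply Lemma 2.3 to $V_j$ with $z=0$ and $y=(\tau P_{1/j}\rho_u)^{1/k}$, and let $j\to\infty$. Together with Jensen's inequality this gives
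$$\sigma_k^{1/k}(A_{u_t})\ge e^{-2\Lambda t}P_t\big((\tau\rho_u)^{1/k}\big)\ge e^{-2\Lambda t}\tau^{1/k}e^{-2(P_tu-G(u))}.$$
The lemma follows, because $P_tu-u_t\to0$ uniformly and $G(u_t)\to G(u)$. ∎

*Proof of Theorem 2(2).* Suppose that $u$ solves (4.1). We first show that $\mathcal M$ is bounded below. The smooth measures $\beta_t=\sigma_k[u_t]-\tau_t\rho_{u_t}dV$ are nonnegative and converge to $\beta$. By Proposition 5.2(a) in the Appendix, $u_t$ minimizes
$$\mathcal F(v)=-\mathcal E(v)+\int v\,d\beta_t+\tau_tG(v)$$
on $\mathcal C_k^+$. Define $U_t$ and $\mathcal M_t$ as in Section 4.2, with $(\beta_t,\tau_t)$ in place of $(\beta,\tau)$.

Jensen's inequality gives $G(v)\le\int vf+\frac1n\int f\log f$, with equality for $f=\rho_v$. So by (4.7) there is a constant $c_t$ such that, for all smooth positive probability densities $f$,
$$\tau_t\mathcal M_t(f)+c_t\ge\mathcal F(U_t(f))\ge\mathcal F(u_t)=\tau_t\mathcal M_t(\rho_{u_t})+c_t.$$
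By Lemma 4.4 and Proposition 3.2, $\mathcal M_t(\rho_{u_t})\ge-C$. Letting $t\to0$ gives $\mathcal M(f)\ge-C$. By approximation this holds for all bounded probability densities.

Now choose $x$ with $\beta(\{x\})=a$, and let $f$ be the uniform density on $B(x,\sqrt t)$. Then $\frac1n\int f\log f=\ell(t)+O(1)$. For $v=U((1-\theta)+\theta f)$ we have
$$\sigma_k[v](B(x,\sqrt t))\ge a+\theta\tau,\qquad\int fv\le P_tv(x)+C\le C,$$
where the last two inequalities come from (2.1). Lemma 4.3(b) and Fatou's lemma give
$$\limsup_{t\to0}\frac{\mathcal M(f)}{\ell(t)}\le1-\bar\gamma.$$
Hence $\bar\gamma\le1$, and (4.6) shows that $\tau+2a\le\kappa_*$. ∎

### 4.4. Uniqueness

Let $\operatorname{Aut}(\beta)$ be the group of conformal diffeomorphisms preserving $\beta$. If $M$ is not conformal to the round sphere, the whole conformal group is compact [LF, Ob]. On the sphere, a divergent sequence of Möbius maps has a subsequence which converges to a constant, locally uniformly away from one point. A finite measure preserved by such a sequence is supported on at most two points.

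Thus $\operatorname{Aut}(\beta)$ is compact outside the exceptional case of Theorem 2(3). When it is compact, we average the functions $v$ with $g_v=\Phi^*g$ over $\Phi\in\operatorname{Aut}(\beta)$. By the convexity of $\mathcal C_k^+$ this gives an invariant admissible metric. So in that case we may assume that $\operatorname{Aut}(\beta)$ acts by isometries of $g$.

For a conformal diffeomorphism $\Phi$, define $\Phi^\#u$ by $g_{\Phi^\#u}=\Phi^*g_u$.

*Proof of Theorem 2(3).* Let $u,v$ solve (4.1), and let $w=u-v$.

*Step 1: the convexity defect tends to zero.* Take the same $\tau_t$ for $u$ and $v$ in Lemma 4.4, and put
$$\beta_0=\sigma_k[u_t]-\tau_t\rho_{u_t}dV\ge0,\qquad\beta_1=\sigma_k[v_t]-\tau_t\rho_{v_t}dV\ge0.$$
The integrals $\int w_t\,d(\sigma_k[u]-\sigma_k[v])=\tau\int w_t(\rho_u-\rho_v)$ are bounded. So (3.5) gives $\int_0^1\omega^n\,ds/s<\infty$, and $\eta_t(w_t)\to0$ along a sequence $t\to0$. All limits below are taken along this sequence or a subsequence. By (3.4),
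$$I:=\int(v_t-u_t)\,d(\beta_0-\beta_1)=-\tau\int w_t(\rho_u-\rho_v)+\tau_t\int w_t(\rho_{u_t}-\rho_{v_t})+o(1)\to0.$$

Let $u^\theta$ be the path (5.1) from $u_t$ to $v_t$ with $\varepsilon=t$. By Proposition 5.2(b), $G(u^\theta)$ differs from its affine interpolation by $o(1)$. In particular it is bounded. We also have
$$u^\theta\le(1-\theta)u_t+\theta v_t\le C,\qquad\int u^\theta\ge G(u^\theta)\ge-C.$$
So the functions $u^\theta$ form a relatively compact family, and $\rho_{u^\theta}\ge c$. By Fatou's lemma all limits of this family have finite volume. Hence Lemma 4.2 applies to its closure, after subtracting mean values. In particular the $\rho_{u^\theta}$ are uniformly integrable. We may assume that $u^{1/2}\to h$, where
$$h\le\tfrac12(u+v),\qquad G(h)=\tfrac12\big(G(u)+G(v)\big).\tag{4.10}$$

*Step 2: the midpoint is a solution.* Let $z\in\mathcal C_k^+$ solve $\sigma_k[z]=\beta_0+\tau_t\rho_{u^{1/2}}dV$, and let $\mathcal F_0$ be as in Proposition 5.2. Since $G$ is concave along line segments,
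$$\mathcal F_0(z)-\mathcal F_0(u^{1/2})\le\mathcal E(u^{1/2})-\mathcal E(z)+\int(z-u^{1/2})\,d\sigma_k[z]\le-c\int|\nabla(z-u^{1/2})|^n.$$
The last inequality follows by integrating (3.2) along the segment from $u^{1/2}$ to $z$. By Proposition 5.2 the left side is at least $-I-t$. So $\nabla(z-u^{1/2})\to0$ in $L^n$, and Theorem 1 gives
$$\sigma_k[h]=\beta+\tau\rho_h\,dV.$$

*Step 3: the path follows conformal diffeomorphisms.* Let $X$ be the vector field of Lemma 5.1. Since $\rho_{u^\theta}\ge c$, we have $\int_0^1\|\mathcal DX\|_2^2\,d\theta\to0$. Write $X=K+Y$, where $K$ is the $L^2$ projection of $X$ onto the conformal Killing fields. The operator $\mathcal D$ has injective symbol, so $\|Y\|_{W^{1,2}}\le C\|\mathcal DX\|_2$.

Let $\Phi_\theta$ be the flow of the time-dependent field $nK$, and let $\hat u^\theta=u^\theta-G(u^\theta)$. By (5.2),
$$\frac d{d\theta}\Phi_\theta^\#\hat u^\theta=\big(\partial_\theta\hat u^\theta+n\langle K,\nabla u^\theta\rangle-\operatorname{div}K\big)\circ\Phi_\theta=\big(\operatorname{div}Y-n\langle Y,\nabla u^\theta\rangle\big)\circ\Phi_\theta.$$
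Since $\|\nabla u^\theta\|_2\le C$, the function in the last bracket tends to zero in $L^1([0,1]\times M)$. Hence $\|\Phi_\theta^\#\hat u^\theta-\hat u^0\|_1\to0$ uniformly, as long as $\Phi_\theta$ stays in a fixed compact set of the conformal group.

We check that it does stay in such a set. Only the sphere needs an argument. Suppose that Möbius maps $\Phi$ diverge. Along a subsequence, they send the complement of a fixed small ball into balls of radius tending to zero. By uniform integrability, the integral of $e^{-n\Phi^\#\hat u^\theta}$ over that complement tends to zero, uniformly over our family. By Jensen's inequality, $\|\Phi^\#\hat u^\theta\|_1\to\infty$. Thus $\|\Phi^\#\hat u^\theta-\hat u^0\|_1\le1$ confines $\Phi$ to a fixed compact set. For small $t$, continuity in $\theta$ shows that $\Phi_\theta$ never leaves a compact neighborhood of this set.

Passing to the limit at $\theta=1$ and $\theta=\frac12$, we obtain conformal diffeomorphisms $\Phi,\Psi$ with
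$$v-G(v)=\Phi^\#(u-G(u)),\qquad h-G(h)=\Psi^\#(u-G(u)).\tag{4.11}$$
The functions $u,v,h$ all solve the equation in (4.1) with the same $\beta$. Hence $\Phi,\Psi\in\operatorname{Aut}(\beta)$. This proves the first assertion.

*Step 4: the compact case.* If $\operatorname{Aut}(\beta)$ is compact, then $\Phi$ and $\Psi$ are isometries of $g$. Integrating (4.11) gives $G(v)=G(u)$ and $\int h=G(h)-G(u)$. By (4.10), $\int h=0$, and therefore $h=\frac12(u+v)$. Now the second relation in (4.10) is the case of equality in the Cauchy–Schwarz inequality for $e^{-nu/2}$ and $e^{-nv/2}$. Hence $u=v$. ∎

## 5. Appendix

In this section we derive the form of geodesic convexity used above. The computation is that of [GS] and [HXZ], except that we keep the remainder term in Andrews' Poincaré inequality.

We quote two results from [HXZ]. The first is their Theorem 1. For $u^0,u^1\in\mathcal C_k^+$ and $\varepsilon>0$, there is a smooth path $u=u^\theta$ in $\mathcal C_k^+$, $0\le\theta\le1$, which joins them and satisfies the Gursky–Streets equation
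$$\ddot u\,\sigma_k(A_u)-T_u(\nabla\dot u,\nabla\dot u)=\varepsilon.\tag{5.1}$$
Here dots denote derivatives in $\theta$. In particular $\ddot u>0$, and $\ddot{\mathcal E}=\varepsilon$ by (3.1).

The second is a pointwise inequality from their Appendix. If $n=2k$ and a metric has Schouten tensor $A\in\Gamma_k^+$, then
$$T_{k-1}(A)/\sigma_k(A)\ge(n-1)Ric^{-1}.$$

For a vector field $X$, let $\mathcal DX$ be the trace-free symmetric part of $\nabla X$. As a $(1,1)$-tensor it is conformally invariant.

**Lemma 5.1.** *Along (5.1) there is a smooth family of vector fields $X$ such that*
$$\operatorname{div}X-n\langle X,\nabla u\rangle=\dot u-\dot G,\qquad\ddot G\ge\int|\mathcal DX|^2\rho_u.\tag{5.2}$$

*Proof.* The function $\phi=\dot u-\dot G$ has mean zero for $g_u$. Solve $\Delta_{g_u}f=\phi$, and let $X$ be the $g_u$-gradient of $f$. This gives the first identity. Write $Ric$ for $Ric(g_u)$. Bochner's formula gives
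$$\int\big(Ric(X,X)+|\mathcal DX|^2\big)\rho_u=\frac{n-1}n\int\phi^2\rho_u.$$
By (5.1) and the pointwise inequality for $g_u$,
$$\ddot u\ge(n-1)Ric^{-1}(d\phi,d\phi)\ge-2n\,d\phi(X)-\frac{n^2}{n-1}Ric(X,X).$$
Since $\int d\phi(X)\rho_u=-\int\phi^2\rho_u$, we obtain
$$\ddot G=\int\ddot u\,\rho_u-n\int\phi^2\rho_u\ge\frac{n^2}{n-1}\int|\mathcal DX|^2\rho_u.\qquad∎$$

**Proposition 5.2.** *Let $u^0,u^1\in\mathcal C_k^+$ and $\tau'>0$. For $i=0,1$ put*
$$\beta_i=\sigma_k[u^i]-\tau'\rho_{u^i}dV,\qquad\mathcal F_i(v)=-\mathcal E(v)+\int v\,d\beta_i+\tau'G(v).$$

(a) *If $\beta_0\ge0$, then $u^0$ minimizes $\mathcal F_0$ on $\mathcal C_k^+$.*

(b) *If $\beta_0,\beta_1\ge0$ and $I=\int(u^1-u^0)\,d(\beta_0-\beta_1)$, then along (5.1)*
$$\tau'\int_0^1\ddot G\,d\theta\le I+\varepsilon,\qquad\mathcal F_0(u^{1/2})\le\mathcal F_0(u^0)+I+\varepsilon.$$

*Proof.* The function $u^i$ is a critical point of $\mathcal F_i$. If $\beta_i\ge0$, then $\ddot{\mathcal F}_i\ge\tau'\ddot G-\varepsilon$ along the path. For $i=0$ and $i=1$ respectively, Taylor's formula gives
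$$\mathcal F_0(u^1)-\mathcal F_0(u^0)\ge\tau'\int_0^1(1-\theta)\ddot G\,d\theta-\frac\varepsilon2,\qquad
\mathcal F_1(u^0)-\mathcal F_1(u^1)\ge\tau'\int_0^1\theta\,\ddot G\,d\theta-\frac\varepsilon2.$$
Since $\ddot G\ge0$ and $u^1$ is arbitrary, letting $\varepsilon\to0$ in the first inequality proves (a).

In case (b) the two left sides are nonnegative and their sum is $I$. Adding the two inequalities gives the first estimate. The second follows from $\ddot{\mathcal F}_0\ge-\varepsilon$ and $0\le\mathcal F_0(u^1)-\mathcal F_0(u^0)\le I$. ∎

## References

[BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, J. Reine Angew. Math. 751 (2019).

[Bm] R. Berman, *A thermodynamical formalism for Monge–Ampère equations, Moser–Trudinger inequalities and Kähler–Einstein metrics*, Adv. Math. 248 (2013).

[Bn] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. 200 (2015).

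[CGY1] S.-Y. A. Chang, M. Gursky, P. Yang, *An equation of Monge–Ampère type in conformal geometry, and four-manifolds of positive Ricci curvature*, Ann. of Math. 155 (2002).

[CGY2] S.-Y. A. Chang, M. Gursky, P. Yang, *An a priori estimate for a fully nonlinear equation on four-manifolds*, J. Anal. Math. 87 (2002).

[Ch] S.-Y. S. Chen, *Local estimates for some fully nonlinear elliptic equations*, Int. Math. Res. Not. (2005).

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

[Di] S. Dinew, *Uniqueness in $\mathcal E(X,\omega)$*, J. Funct. Anal. 256 (2009).

[DHM] G. Dolzmann, N. Hungerbühler, S. Müller, *Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side*, J. Reine Angew. Math. 520 (2000).

[FP] J. Fang, N. C. Phuc, *Uniqueness for the $k$-Hessian equation with measure data*, arXiv:2612.45310.

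[FW] H. Fang, W. Wei, *$\sigma_2$ Yamabe problem on conic 4-spheres*, arXiv:1810.05073.

[Ga] L. Gårding, *An inequality for hyperbolic polynomials*, J. Math. Mech. 8 (1959).

[GS] M. Gursky, J. Streets, *A formal Riemannian structure on conformal classes and uniqueness for the $\sigma_2$-Yamabe problem*, Geom. Topol. 22 (2018).

[GVW] P. Guan, J. Viaclovsky, G. Wang, *Some properties of the Schouten tensor and applications to conformal geometry*, Trans. Amer. Math. Soc. 355 (2003).

[GZ] V. Guedj, A. Zeriahi, *The weighted Monge–Ampère energy of quasiplurisubharmonic functions*, J. Funct. Anal. 250 (2007).

[Ha] R. Hamilton, *Four-manifolds with positive curvature operator*, J. Differential Geom. 24 (1986).

[He] W. He, *The Gursky–Streets equations*, Math. Ann. 381 (2021).

[HXZ] W. He, L. Xu, M. Zhang, *The Gursky–Streets equation and its application to the $\sigma_k$ Yamabe problem*, arXiv preprint (2019).

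[LF] J. Lelong-Ferrand, *Transformations conformes et quasi-conformes des variétés riemanniennes compactes*, Acad. Roy. Belg. Cl. Sci. Mém. 39 (1971).

[LN] Y. Y. Li, L. Nguyen, *Existence and uniqueness of Green's functions to nonlinear Yamabe problems*, arXiv:2001.00993.

[LT] F. Luo, G. Tian, *Liouville equation and spherical convex polytopes*, Proc. Amer. Math. Soc. 116 (1992).

[MW] X.-N. Ma, W. Wu, *$\sigma_k$-Yamabe measure*, arXiv:2407.17736.

[Ob] M. Obata, *The conjectures on conformal transformations of Riemannian manifolds*, J. Differential Geom. 6 (1971).

[Tr] M. Troyanov, *Prescribing curvature on compact surfaces with conical singularities*, Trans. Amer. Math. Soc. 324 (1991).

[TW] N. Trudinger, X.-J. Wang, *Hessian measures II*, Ann. of Math. 150 (1999).

[V] J. Viaclovsky, *Conformal geometry, contact geometry, and the calculus of variations*, Duke Math. J. 101 (2000).
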